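\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.8cm]{geometry}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\eps}{\epsilon}
\newcommand{\jb}[1]{\langle #1\rangle}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\div}{\operatorname{div}}
\def\d{\partial}
\def\w{\mathsf{w}}
\def\cB{{\mathcal B}}\def\cC{{\mathcal C}}\def\cD{{\mathcal D}}
\def\cE{{\mathcal E}}\def\cF{{\mathcal F}}\def\cG{{\mathcal G}}
\def\cH{{\mathcal H}}\def\cK{{\mathcal K}}\def\cL{{\mathcal L}}
\def\cM{{\mathcal M}}\def\cN{{\mathcal N}}\def\cT{{\mathcal T}}
\def\cX{{\mathcal X}}\def\cZ{{\mathcal Z}}

\begin{document}
\title[Velocity blow-up from analytic data]
{Blow-up of the velocity for the incompressible Euler equations with analytic data
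in high dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In every large enough dimension $N$, we construct a divergence-free vector field of the
form $P(x)e^{-|x|^2}$, with $P$ a polynomial, for which the solution of the unforced
incompressible Euler equations in $\R^N$ breaks down in finite time. The velocity itself
becomes unbounded near the origin. The singularity is the collapse of a slender swirling
vortex. It is asymptotically self-similar with two different length scales, and it is
stable in finite codimension within a class of symmetric analytic data. The proof uses no
computer assistance.
\end{abstract}
\maketitle

An ideal incompressible fluid that fills $\R^N$ and is subject to no force obeys
\begin{equation}\label{eq:dd}
\d_t\rho+u\cdot\nabla\rho=0,\qquad \rho(\d_tu+u\cdot\nabla u)+\nabla\Pi=0,\qquad \div u=0,
\end{equation}
where $\rho$ is the density, $u$ the velocity and $\Pi$ the pressure. If
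$\rho_0\equiv1$, these are the classical Euler equations
\begin{equation}\label{eq:euler}
\d_tu+u\cdot\nabla u+\nabla\Pi=0,\qquad \div u=0 .
\end{equation}
R.~Danchin \cite{Da} proved that \eqref{eq:dd} is locally well-posed in all dimensions
$N\ge2$, for finite energy data in Besov spaces of Lipschitz functions, and gave a
continuation criterion of Beale--Kato--Majda type (see also \cite{DF}). Such a theory
leaves open whether, how, and for which data the solutions break down.

Much has been learnt since. Self-similar blow-up for \eqref{eq:euler} with $C^{1,\alpha}$
velocity was found by T.~Elgindi \cite{El}; see \cite{Ch,SWZZ} for larger exponents and
higher dimensions. In the presence of a wall, J.~Chen and T.~Hou \cite{CH} gave a
computer-assisted proof of blow-up from smooth data. Without boundary, the multiscale
method of D.~C\'ordoba and L.~Mart\'inez-Zoroa \cite{CM} recently led to singularities from
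$C^\infty$ data, in $\R^3$ \cite{OA,Zh} and on the torus \cite{ABC}. For \eqref{eq:dd} in
the plane, see \cite{CLM} (with a force) and \cite{DD}.

In \cite{OA,Zh,ABC}, the datum contains infinitely many localized oscillations, one for each
scale that the solution will visit. A real-analytic datum cannot be prepared in this
way. Moreover, the quantity that is shown to blow up is the gradient of the velocity, and
in \cite{ABC} the velocity is proved to remain bounded. Unbounded velocities are known for
the Navier--Stokes equations with a force (see \cite{NS} and the references therein). To
our knowledge, the following two questions were open for \eqref{eq:dd} and
\eqref{eq:euler} in $\R^N$, whatever the dimension. Can a finite energy solution with
analytic data blow up, all its small scales being generated by the equations? Can the
velocity of a smooth finite energy solution become unbounded near a point? We answer
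both in the affirmative when $N$ is large.
\smallbreak
Here is the mechanism. Write $N=2+n$ and consider a thin vortex swirling around
$\{0\}\times\R^n$. The pressure in its core is lowest where the core is thinnest. If the
circulation is carried by a very thin shell, the core moves along $\R^n$ like a gas whose
density is the area of the cross-section. For $n=1$ this is the classical picture of
area-varying waves \cite{LA}. As $n\to\infty$, the self-similar motions of this gas are
governed by a planar differential system. We show that, for some exponents, it has an
analytic solution along which the core empties in finite time. From it we build a profile
for the slender (hydrostatic) equations, with a circulation vanishing on the axis to a
high but finite order.

Such a thin shell is prone to the Kelvin--Helmholtz instability, and hydrostatic
equations lose a derivative. However, the coefficient of the loss is here $O(n^{-1/2})$,
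whereas zooming in on the singularity increases the radius of analyticity at a rate
independent of $n$. For large $n$ the gain wins, and only finitely many unstable
directions remain.

Several ideas come from earlier work. Using the dimension as a large parameter was
proposed by T.~Drivas and T.~Elgindi \cite{DE} and by E.~Miller and T.-P.~Tsai
\cite{Mi,MT}. Swirl-free flows with our symmetry are studied in \cite{CJL,Ya}. A swirling
core collapsing at two rates also appears in the forced Navier--Stokes constructions
mentioned above. The selection of exponents by smoothness, followed by stability in finite
codimension, is the strategy of F.~Merle, P.~Rapha\"el, I.~Rodnianski and J.~Szeftel
\cite{MRRS} for compressible fluids. Analytic spaces are the usual setting for
hydrostatic equations \cite{KTVZ}, and our selection argument belongs to the family of
asymptotics beyond all orders \cite{KS}.
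\smallbreak
Section \ref{s:results} contains the statements. Section \ref{s:tools} reduces the
equations and recalls an abstract Cauchy--Kovalevskaya theorem. Section \ref{s:elliptic}
gives elliptic estimates that are uniform in the dimension and in the aspect ratio. The
profile is built in Section \ref{s:profile}, and the theorems are proved in Section
\ref{s:proof}. The planar system is treated in the appendix.
\medbreak
\noindent\emph{Notation.} The positive constants $C$ and $c$ may change from line to line.
They are independent of $n$ until $n$ is fixed in Subsection \ref{ss:map}, whereas $C_n$
may depend on $n$. We write $a\asymp b$ if $cb\le a\le Cb$, and set
$\jb a=(1+|a|^2)^{1/2}$. The unknown holomorphic functions of Sections \ref{s:profile} and
\ref{s:proof} are real at real points.

\section{Main results}\label{s:results}

\begin{thm}\label{th:main}
For every $\gamma_0>0$ there is an integer $N_0$ such that the following holds for all
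$N\ge N_0$. There exist $T>0$, $\gamma\in(0,\gamma_0)$ and a polynomial map
$P:\R^N\to\R^N$ such that
$$u_0(x)=P(x)e^{-|x|^2}$$
is divergence-free and the solution of \eqref{eq:euler} with datum $u_0$ has the following
properties:
\begin{itemize}
\item $u\in\cC^1([0,T);W^{k,p}(\R^N))$ for all $k\ge0$ and $1\le p\le\infty$;
\item $\|u(t)\|_{L^\infty}\le C(T-t)^{\gamma-1}$ on $[0,T)$;
\item $|u(t,x_t)|\ge c(T-t)^{\gamma-1}$ for $t$ close to $T$, at points $x_t$ that tend to $0$.
\end{itemize}
The constants $C$ and $c$ may depend on $N$.
\end{thm}

To describe the singularity, write $x=(z,y)\in\R^2\times\R^n$, $R=|z|^2$ and $s=|y|^2$.
Our solutions have the form
\begin{equation}\label{eq:ansatz}
u=\Bigl(-b\,z+\frac{\omega}{\sqrt n}\,z^\perp,\ \frac vn\,y\Bigr),
\end{equation}
where $b$, $\omega$ and $v$ are functions of $(t,R,s)$.

\begin{thm}\label{th:profile}
The solution in Theorem \ref{th:main} is asymptotically self-similar. More precisely, let
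$\mu=2\gamma$. There exist $\ell\in(0,\mu/8)$ and analytic functions $b_*,v_*,\omega_*$, with
$\omega_*>0$ for $R>0$, such that, with $\tau=T-t$ and $\alpha=2-\mu+\ell$,
$$
\bigl(\tau b,\ \tau v,\ \tau^{\alpha-\ell/2}\omega\bigr)(t,\tau^\alpha R,\tau^\mu s)
=(b_*,v_*,\omega_*)(R,s)+O(\tau^c)
$$
uniformly in $R,s\ge0$.
\end{thm}

Let us make some comments.
\begin{itemize}
\item The datum $(\rho_0,u_0)=(1,u_0)$ satisfies the hypotheses of \cite[Theorem 1]{Da} for
all admissible indices. So in high dimension no assumption of regularity or Gaussian decay,
not even analyticity on $\C^N$, makes that theorem global in time or keeps the velocity
bounded.
\item The core has radius $\tau^{\alpha/2}$ and length $\tau^{\mu/2}$, with $\alpha$ close
to $2$ and $\mu$ close to $0$. Accordingly, the profile solves the hydrostatic limit of
\eqref{eq:euler} rather than \eqref{eq:euler} itself.
\item The blow-up survives any small symmetric analytic perturbation of the datum, once
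finitely many parameters have been readjusted. See Proposition \ref{p:shoot} for the exact
statement.
\item Our argument gives no explicit $N_0$ and says nothing about $N=2$ or $3$. We treat
neither nonconstant densities nor nonsymmetric perturbations, and we do not prove that the
origin is the only singular point.
\end{itemize}

\section{Tools}\label{s:tools}

\subsection{The reduced equations}
Set
$$Z=2R\d_R,\qquad Y=2s\d_s,\qquad \Delta_z=4R\d_R^2+8\d_R,\qquad
\Delta_y=4s\d_s^2+2(n+2)\d_s .$$
The last two operators are the radial Laplacians of $\R^4$ and $\R^{n+2}$. Given a stream
function $\psi$, define
\begin{equation}\label{eq:vb}
v=\psi+\tfrac12Z\psi=\d_R(R\psi),\qquad b=\tfrac12\psi+\tfrac1{2n}Y\psi .
\end{equation}
Then $2\d_R(Rb)=v+\frac2nsv_s$, which means that \eqref{eq:ansatz} is divergence-free.
The function $q:=v_R+nb_s$ equals $\frac14(\Delta_z+\Delta_y)\psi$. With
$D_t=\d_t-bZ+\frac vnY$, the acceleration $\d_tu+u\cdot\nabla u$ is
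$$
\Bigl(\bigl(b^2-D_tb-\tfrac1n\omega^2\bigr)z+\tfrac1{\sqrt n}(D_t\omega-2b\omega)z^\perp,\
\tfrac1n\bigl(D_tv+\tfrac1nv^2\bigr)y\Bigr).
$$
Using the incompressibility relation, one finds
$$\d_R\bigl(D_tv+\tfrac1nv^2\bigr)=\bigl(D_t-(1-\tfrac2n)v\bigr)v_R,\qquad
\d_s(D_tb-b^2)=\bigl(D_t-(1-\tfrac2n)v\bigr)b_s .$$
Hence the acceleration is a gradient if and only if
\begin{equation}\label{eq:reduced}
D_tq=(1-\tfrac2n)vq-\d_s(\omega^2),\qquad D_t\omega=2b\omega .
\end{equation}

Let $\alpha>\mu>0$, $\ell=\alpha+\mu-2$ and $\tau=T-t=Te^{-\sigma}$. We write the physical
unknowns as $\tau^{-1}(\psi,v,b)$, $\tau^{-1-\alpha}q$ and $\tau^{\ell/2-\alpha}\omega$, where
the new functions are evaluated at $(\sigma,R/\tau^\alpha,s/\tau^\mu)$. Relations
\eqref{eq:vb} are unchanged, and \eqref{eq:reduced} becomes
\begin{equation}\label{eq:S}
\left\{\begin{array}{l}
(\d_\sigma+\cD+1+\alpha)q=(1-\frac2n)vq-\d_s(\omega^2),\\[1ex]
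(\d_\sigma+\cD+\alpha-\frac\ell2)\omega=2b\omega,\\[1ex]
(\Delta_z+\eps^2\Delta_y)\psi=4q,
\end{array}\right.
\qquad \cD=\bigl(\tfrac\alpha2-b\bigr)Z+\bigl(\tfrac\mu2+\tfrac vn\bigr)Y .
\end{equation}
Here $\eps=\tau^{(\alpha-\mu)/2}$ is the aspect ratio. The profile will be a steady solution
for $\eps=0$.

\subsection{A Cauchy--Kovalevskaya lemma}
Let $(X_\theta)_{\theta_1\le\theta\le\theta_2}$ be Banach spaces with
$X_\theta\subset X_{\theta'}$ and $\|\cdot\|_{\theta'}\le\|\cdot\|_\theta$ for $\theta'<\theta$.
Let $F(\sigma,f)$ be continuous from $[0,L]\times\{\|f\|_\theta<r\}$ to $X_{\theta'}$ for all
$\theta'<\theta$. We use T.~Nishida's theorem \cite{Ni} in the following normalized form. If
$$\|F(\sigma,f)-F(\sigma,g)\|_{\theta'}\le\frac{a}{\theta-\theta'}\|f-g\|_\theta
\quad\text{and}\quad \|F(\sigma,0)\|_\theta\le\frac{2ar}{\theta_2-\theta},$$
then $\d_\sigma f=F(\sigma,f)$, $f(0)=0$ has a unique solution satisfying
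$\|f(\sigma)\|_\theta<r$ for $\sigma\le L$ and $a\sigma<c_0(\theta_2-\theta)$. The constant
$c_0>0$ is absolute, as one sees by rescaling $f$, $\sigma$ and $\theta$.

A large Lipschitz constant does no harm as long as it involves no loss of derivative.

\begin{lem}\label{l:CK}
Assume instead that
$\|F(\sigma,f)-F(\sigma,g)\|_{\theta'}\le\bigl(C_1+\frac a{\theta-\theta'}\bigr)\|f-g\|_\theta$,
with $2aL<c_0(\theta_2-\theta_1)$. If $r_0:=\|f_0\|_{\theta_2}+\sup_\sigma\|F(\sigma,0)\|_{\theta_2}$
is small enough, then the solution with datum $f_0$ exists on $[0,L]$ and
$\|f(\sigma)\|_{\theta_1}\le C_2r_0$, where $C_2$ depends only on $C_1$, $a$ and $\theta_2-\theta_1$.
\end{lem}
\begin{proof}
Cut $[0,L]$ and $[\theta_1,\theta_2]$ into $J$ equal parts, with
$(1+C_1)(\theta_2-\theta_1)\le Ja$. On the first time interval and the top interval of radii,
Nishida's theorem applies to $f-f_0$, with $2a$ and $r_0$ in place of $a$ and $r$. The
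existence time exceeds $L/J$. Repeat this $J$ times.
\end{proof}

\section{Elliptic estimates}\label{s:elliptic}

From now on, functions of $(R,s)$ are also viewed as functions of
$x=(z,y)\in\R^4\times\R^{n+2}$, or of complex $x$, through $R=z\cdot z$ and $s=y\cdot y$. Thus
$Z=z\cdot\nabla_z$ and $Y=y\cdot\nabla_y$. We set
$$\Omega_\theta=\{(z,y)\in\C^4\times\C^{n+2}:\ |\Im z|<\theta,\ |\Im y|<\theta\}.$$
Denoting the heat kernel of either factor by $K_t$, we solve the last equation of
\eqref{eq:S} by
$$\psi=\cB_\eps q:=-4\int_0^\infty\bigl(K_t\otimes K_{\eps^2t}\bigr)*q\,dt ,$$
where $K_0$ is the Dirac mass. Let $\cB_\eps'=\eps\d_\eps\cB_\eps$ and
$\cB_\eps''=(\eps\d_\eps)^2\cB_\eps$. Dilating $y$ or $z$ gives
\begin{equation}\label{eq:comm}
Y\cB_\eps=\cB_\eps Y-\cB_\eps',\qquad Y\cB_\eps'=\cB_\eps'Y-\cB_\eps'',\qquad
Z\cB_\eps=\cB_\eps(Z+2)+\cB_\eps' .
\end{equation}

\begin{prop}\label{p:ell}
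Let $\varphi(z,y)=(\phi(z,y),ky)$, with $k>0$, be an injective holomorphic map on
$\Omega_\theta$ that restricts to a diffeomorphism of the real space. Assume that
$|D\varphi|+|D^2\varphi|\le C_*$ on $\Omega_\theta$, that $|D\varphi^{-1}|\le C_*$ at real points
(in operator norm), and that $\theta$ is small in terms of $C_*$. Let $0<\nu\le\frac14$,
$1\le a\le\frac32$, $n\ge4$ and $n\eps^2\le1$. If $q$ is holomorphic on $\varphi(\Omega_\theta)$ and
$|q|\le\jb z^{-2-\nu}\jb x^{-a}$, then $\cB_\eps q$ is holomorphic there and
\begin{equation}\label{eq:ell}
|\cB_\eps q|+|Z\cB_\eps q|\le C\jb z^{-\nu}\jb x^{-a},
\end{equation}
where $C$ depends only on $C_*$ and on a lower bound for $\nu$. The same holds for
$\cB_\eps'$ and $\cB_\eps''$ with a constant $C_n$. Finally, for fixed $\theta'<\theta$,
\begin{equation}\label{eq:conv}
|\cB_\eps q-\cB_0q|\le C_n\eps^c\quad\text{on }\ \varphi(\Omega_{\theta'}).
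\end{equation}
\end{prop}
\begin{proof}
In the integral that defines $\cB_\eps q(\varphi(x))$, write the integration variable as
$\varphi(x+h)$ with $h$ real. The resulting formula makes sense for
$x=x_0+i\eta\in\Omega_\theta$, and it gives the holomorphic extension once it is shown to
converge. The same applies to $\nabla_z\cB_\eps q$. The weights, and the $4\times4$ Jacobian
$\det\d_z\phi$, have comparable sizes at $x+h$ and at $x_0+h$.

Let $(h_z,h_y)=\varphi(x_0)-\varphi(x_0+h)$. Then $\varphi(x)-\varphi(x+h)=(h_z+e,h_y)$ with
$$|e|\le C_*|\eta||h|\le\tfrac1{10}(|h_z|+|h_y|).$$
Hence $\Re\,(h_z+e)\cdot(h_z+e)\ge\frac12|h_z|^2-|h_y|^2$, and
$$|K_t(h_z+e)|+\sqrt t\,|\nabla K_t(h_z+e)|\le CK_{4t}(h_z)\,e^{|h_y|^2/2t}.$$
Now $K_{\eps^2t}(h_y)e^{|h_y|^2/2t}$ is a Gaussian of mass $(1-2\eps^2)^{-(n+2)/2}\le C$. Since
$\jb{(z',y')}^{-a}$ is superharmonic in $y'$, a Gaussian average in $y'$ does not increase
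it. After integrating in $t$ we are left with
$$\int_{\R^4}|z-z'|^{-j}\jb{z'}^{-2-\nu}\min\bigl(\jb{z'}^{-a},\jb y^{-a}\bigr)\,dz'
\le C\jb z^{2-j-\nu}\jb x^{-a},\qquad j=2,3,$$
where $(z,y)=\varphi(x_0)$. The inequality holds because $2<2+\nu<2+\nu+a<4$. This proves
\eqref{eq:ell}. The bounds on $\cB'_\eps$ and $\cB''_\eps$ follow in the same way, since
$\eps\d_\eps$ only multiplies $K_{\eps^2t}(h_y)$ by a polynomial in $|h_y|^2/(\eps^2t)$.

At real points, Cauchy's inequality gives
$|K_{\eps^2t}*_yq-q|\le C_n\min(1,\eps\sqrt t)\jb z^{-2-\nu}$. Therefore
$$|\cB_\eps q-\cB_0q|\le C_n\int_0^\infty\min(1,\eps\sqrt t)(1+t)^{-1-\nu/2}\,dt\le C_n\eps^\nu .$$
The three lines theorem and \eqref{eq:ell} then yield \eqref{eq:conv}.
\end{proof}

\section{Construction of the profile}\label{s:profile}

When the shell is infinitely thin and $n=\infty$, the inverse $e^\Phi$ of the area of the
core solves
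\begin{equation}\label{eq:core}
\beta+\mu s\d_s(\mu s\d_s+1)\Phi=\d_se^{\Phi},\qquad \Phi(0)=0,\qquad \beta=2-\mu .
\end{equation}
The point $s=0$ is an irregular singular point, so an analytic solution can be expected
only for special values of $\mu$. Let $D_c$ be the set of complex numbers at distance less
than $c$ from the sector $|\arg s|\le c$. The following result is proved in the appendix.

\begin{prop}\label{p:core}
There are arbitrarily small $\mu_0>0$ for which \eqref{eq:core}, with $\mu=\mu_0$ and
$\beta=\beta_0=2-\mu_0$, has a holomorphic solution $\Phi_0$ on some $D_c$ such that:
\begin{enumerate}
\item[(i)] $v_0:=\beta_0+\mu_0s\Phi_0'$ is $O(\jb s^{-1/\mu_0})$ and $E_0:=e^{\Phi_0}$ is
$O(\jb s^{-\beta_0/\mu_0})$;
\item[(ii)] the linearization of \eqref{eq:core} with respect to $(\Phi,\mu)$ at
$(\Phi_0,\mu_0)$ has no nonzero solution that is holomorphic near $s=0$.
\end{enumerate}
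\end{prop}

We fix such a $\mu_0\le1/8$. This section is devoted to the proof of the following.

\begin{prop}\label{p:profile}
For all large $n$ there exist $\mu\in(\mu_0/2,2\mu_0)$, $\ell\in(0,\mu/8)$ and a steady
solution $(q_*,\omega_*,\psi_*)$ of \eqref{eq:S} with $\eps=0$ and $\alpha=2-\mu+\ell$. It is
holomorphic on the polydiscs
$$|R-R_0|<c(1+R_0),\quad|s-s_0|<c(1+s_0)\qquad(R_0,s_0\ge0),$$
where, with $\varrho=1+|R|^{1/\alpha}+|s|^{1/\mu}$, it satisfies
\begin{equation}\label{eq:decay}
|\psi_*|\le C\varrho^{-1},\qquad|\omega_*|\le C\varrho^{\ell/2-\alpha}.
\end{equation}
Moreover, $\omega_*>0$ for $R>0$, $s\ge0$, and $\alpha-2b_*(R,0)\ge c$ for $R\ge0$. The constants
are independent of $n$.
\end{prop}

\subsubsection*{Step 1. The equations in terms of the circulation}
Let $m$ be a large odd integer. We label the level surfaces of the circulation by $A\ge0$,
the squared circulation being proportional to $A^{m+1}$, and we put $\zeta=A^m$. The
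unknowns are two numbers $\kappa,\mu>0$ and functions $v,\Phi,H,E$ of $(\zeta,s)$. With
$\cT=\kappa\zeta\d_\zeta+\mu s\d_s$ and $\beta:=v(0,0)$, we shall solve
\begin{align}
(\cT+1)v&=E_s-\tfrac1nv(v+2sv_s),\label{eq:La}\\
\cT\Phi&=v-\beta+\tfrac2ns(v_s-v\Phi_s),\qquad\Phi(0,0)=0,\label{eq:Lb}\\
H(\zeta,s)&=\int_0^1e^{-\Phi(a^m\zeta,s)}\,da,\label{eq:Lc}\\
E(\zeta,s)&=\int_\zeta^{+\infty}\frac{d\zeta'}{H(\zeta',s)},\qquad\beta=2-\mu+\kappa.\label{eq:Ld}
\end{align}
Step 5 shows that this system produces a profile, with $R=AH$.

\subsubsection*{Step 2. The functional setting and the limit problem}
Fix $D=D_c$ with $c$ so small that the bounds (i) may be differentiated on $D$ and that
\begin{equation}\label{eq:im}
\int_0^\infty|\Im v_0(e^{-\mu t}s)|\,dt\le\tfrac18\qquad(s\in D,\ \mu\ge\mu_0/2).
\end{equation}
This is possible because $|\Im v_0(s)|\le C|\Im s|\jb s^{-3}$. Let
$d(s)=\min(1,\operatorname{dist}(s,\d D))$, and let $\cX$ be the space of holomorphic functions
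on $D$ with
$$\|f\|:=\sup_D\,\jb s^2\bigl(|f|+d^{1/2}|f'|\bigr)<\infty .$$
Write $(\zeta_t,s_t)=(e^{-\kappa t}\zeta,e^{-\mu t}s)$. As $D$ is convex, $d$ is concave, so
$d(s_t)\ge c(d(s)+\min(t,1))$. Hence, for every $c'>0$,
\begin{equation}\label{eq:gain}
\int_0^\infty e^{-c't}d(s_t)^{-1/2}dt\le C,\qquad
\int_0^\infty e^{-c't}d(s_t)^{-3/2}dt\le Cd(s)^{-1/2}.
\end{equation}
By \eqref{eq:gain} and Cauchy's inequality, the operator
$(\cT+1)^{-1}f=\int_0^\infty e^{-t}f(\zeta_t,s_t)\,dt$ gains one derivative:
\begin{equation}\label{eq:inv}
\sup_\zeta\|(\cT+1)^{-1}f(\zeta,\cdot)\|\le C\sup\,\jb s^2d^{1/2}|f| .
\end{equation}
For small $\kappa$, the same holds with a weight $\jb\zeta$ or $\jb\zeta^2$ on both sides.

For $(\cE,\mu)\in\cX\times\R$ close to $(E_0,\mu_0)$, set
$$v[\cE,\mu]=\frac1\mu\int_0^\infty e^{-t/\mu}\cE'(e^{-t}s)\,dt,\qquad
\Phi[\cE,\mu]=\int_0^s\frac{v[\cE,\mu](s')-\cE'(0)}{\mu s'}\,ds',$$
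$$\cG(\cE,\mu)=\bigl(\cE-e^{\Phi[\cE,\mu]},\ \cE'(0)-2+\mu\bigr).$$
The equation $\cG=0$ is \eqref{eq:core}. The function $\Phi[\cE,\mu]$ has a bounded derivative
and equals $-\mu^{-1}\cE'(0)\log\jb s+O(1)$. So $e^{\Phi[\cE,\mu]}$ depends smoothly on
$(\cE,\mu)$ for the norm $\sup\jb s^3(|f|+|f'|)$, whose unit ball is compact in $\cX$. Thus
$\cG$ is smooth, and $\Lambda:=D\cG(E_0,\mu_0)$ is a compact perturbation of the identity. By
(ii), $\Lambda$ is injective, hence invertible.

\subsubsection*{Step 3. The shell is thin}
We shall choose $M$ large, then $c_1$ and $\eta$ small, then $m$ and $n$ large. In Steps 3
and 4, the constants are independent of these five parameters, and $o(1)$ refers to
$\min(m,n)\to\infty$. Let
$$\cZ=\bigl\{\zeta\in\C:\ \bigl|\zeta-|\zeta|\bigr|<c_1\jb\zeta/\log m\bigr\},\qquad
\chi(\zeta)=\max(1-|\zeta|,0).$$
The set $\cZ$ is star-shaped and contains the circular arc from each of its points $\zeta$
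to $|\zeta|$. In \eqref{eq:Ld} we integrate along that arc and then along the real axis. Let
$\cK$ be the set of pairs $(E,\mu)$, with $E$ holomorphic on $\cZ\times D$, such that
$$|\mu-\mu_0|\le\eta,\qquad\|E(\zeta,\cdot)-\chi(\zeta)E_0\|\le\eta,\qquad
\|E_\zeta(\zeta,\cdot)\|\le M\jb\zeta^{-2}\qquad(\zeta\in\cZ).$$
It is convex, and compact for locally uniform convergence. It is not empty: take
$E=E_0(s)\int_\zeta^\infty(1+\zeta'^k)^{-1}d\zeta'$ with $k$ large in terms of $\eta$.

Given $(E,\mu)\in\cK$, let $\cE=E(0,\cdot)$ and define $\kappa$ by
\begin{equation}\label{eq:kappa}
\kappa\log m=\int_0^1\bigl(E_s(0,0)-E_s(\zeta,0)\bigr)\frac{d\zeta}\zeta .
\end{equation}
The bracket is $\beta_0\zeta+O(\min(\eta,M\zeta))$. So
$\kappa\log m=\beta_0+O(\eta\log(M/\eta))$, which lies in $[1,3]$.

By \eqref{eq:inv}, Equation \eqref{eq:La} is solved by contraction for large $n$.
Differentiating the iteration in $\zeta$, and using $|\chi(\zeta_t)-\chi(\zeta)|\le\kappa t$, we get
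\begin{equation}\label{eq:vest}
\|v-\chi v_0\|\le C\eta,\qquad\|v_\zeta\|\le CM\jb\zeta^{-2},\qquad
\|v(0,\cdot)-v[\cE,\mu]\|\le C/n .
\end{equation}
Next, \eqref{eq:Lb} reads
$$\Phi=\int_0^\infty\bigl(v(\zeta_t,s_t)-\beta\bigr)dt+\Phi_1,\qquad
\Phi_1=\frac2n\int_0^\infty s_t\,(v_s-v\Phi_s)(\zeta_t,s_t)\,dt .$$
After differentiation in $s$, this is by \eqref{eq:gain} a contraction for the norm
$\sup d^{1/2}|\Phi_s|$. We obtain $d^{1/2}|\Phi_s|\le C$ and
$|\Phi_1|+d^{1/2}|\d_s\Phi_1|\le C/n$. By \eqref{eq:vest}, the $\zeta$-derivative of
$\Phi-\Phi_1$ is $O(M\log m/\jb\zeta)$. Hence
\begin{equation}\label{eq:Phiz}
|\Phi(\zeta,s)-\Phi(|\zeta|,s)|\le CMc_1+C/n,\qquad
\Phi(\zeta,s)-\Phi(0,s)=o(1)\ \text{ if }\ |\zeta|\le1/m .
\end{equation}
For $\zeta\ge0$ we have $|\Im(v-\chi v_0)|\le C\eta\min(|s|,\jb s^{-2})$. With \eqref{eq:im} and
\eqref{eq:Phiz}, this gives $|\Im\Phi|\le1$ on $\cZ\times D$. There is therefore no
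cancellation in \eqref{eq:Lc}:
\begin{equation}\label{eq:nocancel}
|H(\zeta,s)|\asymp\int_0^1\bigl|e^{-\Phi(a^m|\zeta|,s)}\bigr|\,da,\qquad d^{1/2}|H_s|\le C|H| .
\end{equation}

Let $\widetilde E=\int_\zeta^\infty d\zeta'/H$. We claim that, uniformly on $\cK$ and $\cZ$,
\begin{equation}\label{eq:claim}
\|1/H(\zeta,\cdot)\|\le C\jb\zeta^{-2},\qquad
\bigl\|\widetilde E(\zeta,\cdot)-\chi(\zeta)e^{\Phi[\cE,\mu]}\bigr\|=o(1).
\end{equation}
For $\zeta\ge0$ we have $e^{-\Phi(\zeta,0)}=m^{S(\zeta)}$, where
$$S(\zeta)=\frac1{\kappa\log m}\int_0^\zeta\bigl(\beta-v(\zeta',0)\bigr)\frac{d\zeta'}{\zeta'} .$$
By \eqref{eq:vest}, $\beta-v(\zeta,0)=\beta_0\min(\zeta,1)+O(\min(\eta,M\zeta))$. By \eqref{eq:La},
this quantity also equals $E_s(0,0)-E_s(\zeta,0)+o(1)\zeta$. In view of \eqref{eq:kappa},
\begin{equation}\label{eq:Sprop}
S\le\tfrac23\ \text{ on }[0,\tfrac12],\qquad \zeta S'\ge\tfrac13\ \text{ on }[\tfrac12,\infty),
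\qquad S(1)=1+o(1).
\end{equation}
Furthermore, splitting the integral for $\Phi$ at $t=\mu^{-1}\log\jb s$ gives
$$\Phi(\zeta,s)-\Phi(\zeta,0)=-\int_0^{\mu^{-1}\log\jb s}v(\zeta_t,0)\,dt+O(1).$$
Since $v(\zeta,0)\ge-C\eta$ and $\beta/\mu\ge7$, we deduce, using \eqref{eq:Phiz} for the second
bound, that
\begin{equation}\label{eq:exp}
c\jb s^{-1}\le m^{-S(\zeta)}|e^{-\Phi(\zeta,s)}|\le C\jb s^{C}\quad(\zeta\ge0),\qquad
|e^{-\Phi(\zeta,s)}|\ge c\jb s^7\quad(0\le\zeta\le1/m).
\end{equation}

Keeping in \eqref{eq:nocancel} only those $a$ with $a^m|\zeta|\le1/m$, we get
$|H|\ge c\jb\zeta^{-1}\jb s^7$. Now fix $\varepsilon\in(0,\frac12)$.

If $|\zeta|\ge1+\varepsilon$, keep instead those $a$ with $a^m\ge(1+\varepsilon)^{-1/2}$. They form
a set of measure at least $c_\varepsilon/m$, on which
$S(a^m|\zeta|)\ge1+\frac16\log|\zeta|-o(1)$. So $|H|\ge\jb s^{-1}|\zeta|^{(\log m)/7}$ for large
$m$ and $n$. The geometric mean of the two lower bounds gives
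$|H|\ge c\jb s^3|\zeta|^{(\log m)/15}$. This proves the first part of \eqref{eq:claim}, and shows
that the region $|\zeta|\ge1+\varepsilon$ contributes $o(1)$ to $\widetilde E$.

If $0\le\zeta\le1-\varepsilon$, those $a$ with $a^m\zeta>1/m$ form a set of measure at most
$(\log m)/m$, on which $S(a^m\zeta)\le1-c\varepsilon$. By \eqref{eq:exp}, they contribute $o(1)$ to
$H$ and to $d^{1/2}H_s$ for bounded $s$. For the other $a$, and bounded $s$,
\eqref{eq:vest} and \eqref{eq:Phiz} show that $\Phi(a^m\zeta,\cdot)-\Phi[\cE,\mu]$ is $o(1)$, and
so is its derivative times $d^{1/2}$. For large $s$, both $1/H$ and $e^{\Phi[\cE,\mu]}$ are
$O(\jb s^{-3})$, as are their derivatives times $d^{1/2}$. Thus
$\|1/H-e^{\Phi[\cE,\mu]}\|=o(1)$.

The remaining interval contributes $O(\varepsilon)$ to $\widetilde E$, and the arc contributes
$o(1)$. As $\varepsilon$ is arbitrary, \eqref{eq:claim} follows.

\subsubsection*{Step 4. The fixed point}
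We correct $\widetilde E$ by one Newton step on the core. Define
$$(\cE^\sharp,\mu^\sharp)=(\cE,\mu)-\Lambda^{-1}\bigl(\cE-\widetilde E(0,\cdot),\ \beta-2+\mu-\kappa\bigr),
\qquad
E^\sharp=\widetilde E+\frac{\widetilde E(\zeta,0)}{\widetilde E(0,0)}\bigl(\cE^\sharp-\widetilde E(0,\cdot)\bigr).$$
By \eqref{eq:vest} and \eqref{eq:claim}, the argument of $\Lambda^{-1}$ is $\cG(\cE,\mu)+o(1)$.
Therefore
$$\|\cE^\sharp-E_0\|+|\mu^\sharp-\mu_0|\le C\eta^2+o(1),\qquad
\|E^\sharp-\chi\cE^\sharp\|=o(1),\qquad\|E^\sharp_\zeta\|\le C\jb\zeta^{-2}.$$
So $(E,\mu)\mapsto(E^\sharp,\mu^\sharp)$ maps $\cK$ into itself, for all $m$ and $n$ above some
threshold. This map is continuous. Indeed, along a convergent sequence in $\cK$, the
functions $v,\Phi,\widetilde E,\cE^\sharp$ form normal families. By dominated convergence their
limit points solve the limiting equations, whose solutions are unique.

The Schauder--Tychonoff theorem gives a fixed point. Since $E^\sharp(0,\cdot)=\cE^\sharp$, the
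argument of $\Lambda^{-1}$ vanishes at that point. Hence $E=\widetilde E$ and $\beta=2-\mu+\kappa$,
and \eqref{eq:La}--\eqref{eq:Ld} is solved. Set
$$\lambda=\kappa/m,\qquad\ell=\kappa+\lambda,\qquad\alpha=\beta+\lambda=2-\mu+\ell .$$
We now fix $m$ so large that $\ell<\mu/8$. From here on, constants may depend on $m$.

\subsubsection*{Step 5. Decay and return to the Eulerian variables}
Let $\tilde\varrho=1+|\zeta|^{1/\kappa}+|s|^{1/\mu}$. By \eqref{eq:claim} and \eqref{eq:inv}, we have
$\|E\|+\|v\|\le C\jb\zeta^{-1}$. So $v$ and $sv_s$ have bounded integrals along
$(\zeta_t,s_t)$ for $0\le t\le\log\tilde\varrho$, and $v-\beta$ has a bounded integral for
$t\ge\log\tilde\varrho$. It follows in turn that
$$\Phi=-\beta\log\tilde\varrho+O(1),\qquad|H|\asymp\tilde\varrho^{\,\beta},\qquad
|E|+d^{1/2}|E_s|\le C\tilde\varrho^{\,\kappa-\beta}=C\tilde\varrho^{\,\mu-2}.$$
Integrating \eqref{eq:La} along the same curve, as a linear equation for $v$, gives
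$|v|\le C\tilde\varrho^{-1}$.

Define $R(A,s)=AH(A^m,s)$, so that $R_A=e^{-\Phi}$. For $s\ge0$, the map $A\mapsto R$ is an
increasing bijection of $\R^+$. On the polydisc of radii $c(1+A_0)$ and $c(1+s_0)$ around a
point with $A_0,s_0\ge0$, we have $|R_A|\asymp\tilde\varrho^{\,\beta}$ and
$|R|\le C(1+A_0)\tilde\varrho^{\,\beta}$. After rescaling, the inverse function theorem shows that
$A(R,s)$ is holomorphic on the polydiscs of the statement. Moreover
$\varrho\le C\tilde\varrho$ there. Viewing $v$ and $A$ as functions of $(R,s)$, set
$$v_*=v,\qquad q_*=\d_Rv,\qquad\psi_*=\int_0^1v(aR,s)\,da,\qquad
\omega_*=\sqrt{\tfrac m{m+1}}\;\frac{A^{(m-1)/2}}H .$$
Then \eqref{eq:decay} holds, because $\alpha>1$ and $|A|\le\tilde\varrho^{\,\lambda}$. Also
$\Delta_z\psi_*=4q_*$, whence $\psi_*=\cB_0q_*$. Let $b_*$ be given by \eqref{eq:vb}.

It remains to check the equations. Consider the vector field
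$\cD'=\lambda A\d_A+(\mu+\frac2nv)s\d_s$ in the variables $(A,s)$. Equation \eqref{eq:Lb} gives
$$\d_A(\cD'R)=R_A\bigl(\alpha-v-\tfrac2ns\,\d_sv|_R\bigr).$$
So $\cD'R=(\alpha-2b_*)R$, that is, $\cD'=\cD$. At $s=0$ we obtain
$\alpha-2b_*=\lambda e^{-\Phi}/H\ge c$. The function $g=R^2\omega_*^2=\frac m{m+1}A^{m+1}$
satisfies $\cD g=\ell g$, which is the second equation of \eqref{eq:S}. Finally,
$E=\int_A^\infty dg/R$, so that
$$\d_sE|_A=-\int_A^\infty\frac{R_s}{R^2}\,dg=\int_R^\infty\d_s(\omega_*^2)\,dR' .$$
Differentiating \eqref{eq:La} in $R$, and using $\d_R\cD v=\cD q_*+(\alpha-v)q_*$, gives the
first equation of \eqref{eq:S}. Proposition \ref{p:profile} is proved.\qed

\section{The proof of Theorems \ref{th:main} and \ref{th:profile}}\label{s:proof}

Take $\mu_0<\gamma_0$, and let $f_*=(q_*,\omega_*)$ be the profile of Proposition
\ref{p:profile}. Set
$$\nu=\mu/4,\qquad\w=\jb z^{-2-\nu}\jb x^{-1}.$$
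As $\ell<\mu/8$ and $\mu\le1/4$, we have
\begin{equation}\label{eq:expo}
(1+\nu)\tfrac\alpha2\le1-c,\qquad(3+\nu)\tfrac\alpha2\le1+\alpha-c,\qquad
(3+\nu)\tfrac\alpha4\le\alpha-\tfrac\ell2-c .
\end{equation}
Since $\jb x\le C\varrho^{\alpha/2}$, \eqref{eq:decay} and Cauchy's inequality imply that, on a
tube whose width is independent of $n$,
\begin{equation}\label{eq:star}
|v_*|+|b_*|\le C\jb x^{-1-c},\qquad|q_*|\le C\w\jb x^{-c},\qquad
|\omega_*|\le C\w^{1/2}\jb x^{-c}.
\end{equation}
The same bounds hold after applying any fixed number of the operators $Y$ and $Z$.

\subsection{The gain of analyticity}
Let $\varphi_\sigma$ be the flow of $V=\bigl((\frac\alpha2-b_*)z,\frac\mu2y\bigr)$.

\begin{lem}\label{l:flow}
At real points, $|D\varphi_{-\sigma}|\le Ce^{-c\sigma}$ for all $\sigma\ge0$.
\end{lem}
\begin{proof}
The matrix $DV$ is bounded. By \eqref{eq:star} and the inequality $\alpha-2b_*(0)\ge c$, its
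symmetric part is at least $c$ outside some annulus $c'\le|x|\le1/c'$. So it suffices to
bound the time that a backward trajectory spends in this annulus. Choose $y_0\le c'/2$ such
that $\alpha-2b_*\ge c$ whenever $|y|\le y_0$. As $|y|$ decays exponentially, the time spent
in $y_0\le|y|\le1/c'$ is bounded. Once $|y|\le y_0$, the component $z$ decays exponentially too.
\end{proof}

Fix $L$ such that $|D\varphi_{-L}|\le1/20$ at real points. Then fix $\theta_0$ so small that,
for $|\sigma|\le L$, the map $\varphi_\sigma$ sends $\Omega_{3\theta_0}$ into the tube where
\eqref{eq:star} holds and satisfies the hypotheses of Proposition \ref{p:ell}, and that
\begin{equation}\label{eq:contract}
\varphi_{-L}(\Omega_{2\theta_0})\subset\Omega_{\theta_0/4}.
\end{equation}
The point is that $L$ and $\theta_0$ \emph{do not depend on $n$}.

For a pair $f=(q,\omega)$ of holomorphic functions of $(R,s)$, let
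$$|f|_x=\sum_{Q\in\{1,Y,Z\}}\Bigl(\frac{|Qq(x)|}{\w(x)}+\sqrt n\,\frac{|Q\omega(x)|}{\w(x)^{1/2}}\Bigr).$$
Let $X_\theta$ be the space of those $f$ for which $|f|_x$ is bounded on $\Omega_\theta$ and
tends to $0$ at infinity, with norm $\|f\|_\theta=\sup_{\Omega_\theta}|f|_x$. We write
$X=X_{\theta_0}$ and $\|\cdot\|=\|\cdot\|_{\theta_0}$. Note that $f_*\in X_{2\theta_0}$.

In the variables $(R,s)$, the flow is $(R,s)\mapsto(e^{\alpha\sigma+h}R,e^{\mu\sigma}s)$ with
$h=O(\jb x^{-1-c})$ for $|\sigma|\le L$. Thus $Yh$, $Zh$ and $\jb x\d_sh$ are $O(\jb x^{-c})$.
This has two consequences for $0\le\sigma\le L$ and $\theta_0/4\le\theta'<\theta\le\theta_0$.
First, the norm
$$\|f\|_{\sigma,\theta}:=\|f\circ\varphi_\sigma\|_\theta$$
is equivalent to the supremum of $|f|_x$ over $\varphi_\sigma(\Omega_\theta)$. Second, if $W$ is a
product of fixed powers of $\jb z$ and $\jb x$, and $|g|\le W$ on $\varphi_\sigma(\Omega_\theta)$, then
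\begin{equation}\label{eq:cauchy}
\jb x^{-1}\bigl(|Yg|+|Zg|\bigr)+|\d_sg|\le\frac{CW}{\theta-\theta'}\quad\text{on }\
\varphi_\sigma(\Omega_{\theta'}).
\end{equation}
For $\d_s$, we use that $s$ ranges over the parabolic regions $|\Im\sqrt s|<\theta$, whose
boundaries are at distance $\theta^2-\theta'^2$ from each other.

\subsection{A priori estimates}
We look for a solution $(q,\omega)=f_*+f$ of \eqref{eq:S}, with $f=(q',\omega')$. Let $v'$ and
$b'$ be associated by \eqref{eq:vb} with
$$\psi'=\cB_\eps q'+\psi_\eps,\qquad\psi_\eps:=(\cB_\eps-\cB_0)q_* .$$
The system becomes
\begin{equation}\label{eq:pert}
(\d_\sigma+V\cdot\nabla)f+\bigl((1+\alpha)q',(\alpha-\tfrac\ell2)\omega'\bigr)=F_\eps(f),
\end{equation}
where the two components of $F_\eps(f)$ are
\begin{gather*}
b'Zq-\tfrac1n(v_*Yq'+v'Yq)+(1-\tfrac2n)(v_*q'+v'q)-\d_s(2\omega_*\omega'+\omega'^2),\\
b'(Z+2)\omega-\tfrac1n(v_*Y\omega'+v'Y\omega)+2b_*\omega' .
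\end{gather*}
Let $\cM f$ be the linear part of $F_0(f)$.

\begin{lem}\label{l:F}
There is $r_n>0$ such that the following holds for $0\le\sigma\le L$ and
$\theta_0/4\le\theta'<\theta\le\theta_0$. If $\eps$, $\|f\|_{\sigma,\theta}$ and
$\|g\|_{\sigma,\theta}$ are at most $r_n$, then
\begin{equation}\label{eq:F1}
\|F_\eps(f)-F_\eps(g)\|_{\sigma,\theta'}\le
\Bigl(C_n+\frac{Cn^{-1/2}}{\theta-\theta'}\Bigr)\|f-g\|_{\sigma,\theta}.
\end{equation}
The operator $\cM$ satisfies the same bound, and $\|F_\eps(0)\|_{\sigma,\theta_0}\le C_n\eps^c$.
Moreover, for fixed $\theta'<\theta$,
\begin{gather}
\|F_\eps(f)-\cM f\|_{\sigma,\theta'}\le C_n\bigl(\|f\|_{\sigma,\theta}^2+\eps^c\bigr),\label{eq:F2}\\
|\cM f|_x\le C_n\jb x^{-c}\|f\|_{\sigma,\theta}\quad\text{on }\ \varphi_\sigma(\Omega_{\theta'}).\label{eq:F3}
\end{gather}
\end{lem}
\begin{proof}
Let $\psi=\cB_\eps q'$. By \eqref{eq:comm} and Proposition \ref{p:ell},
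$$|\psi|+|Y\psi|+|Z\psi|+|ZY\psi|+|Z^2\psi|\le C_n\jb x^{-1}\|f\|_{\sigma,\theta}
\quad\text{on }\ \varphi_\sigma(\Omega_\theta).$$
Next, $Y^2\psi=Y\cB_\eps Yq'-\cB'_\eps Yq'+\cB''_\eps q'$. We apply \eqref{eq:cauchy} to the first
term. As the constant in \eqref{eq:ell} is independent of $n$,
$$|Y^2\psi|\le\Bigl(C_n+\frac C{\theta-\theta'}\Bigr)\|f\|_{\sigma,\theta}
\quad\text{on }\ \varphi_\sigma(\Omega_{\theta'}).$$
Let $Q,Q'\in\{1,Y,Z\}$. By \eqref{eq:comm}, \eqref{eq:ell} with $a=1+c$, and \eqref{eq:star}, we
have $|QQ'\psi_\eps|\le C_n\jb x^{-1-c}$. By \eqref{eq:conv} and Cauchy's inequality, we also
have $|QQ'\psi_\eps|\le C_n\eps^c\jb x^2$. Interpolating,
$|QQ'\psi_\eps|\le C_n\eps^c\jb x^{-1}$ on $\varphi_\sigma(\Omega_{\theta_0})$. This gives the bound
on $F_\eps(0)$.

Now apply $Q$ to $F_\eps(f)$. Among the terms that are linear in $f$ and free of $\psi_\eps$,
only three kinds produce the factor $(\theta-\theta')^{-1}$.
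\begin{itemize}
\item The term $\frac1{2n}Y^2\psi$ in $Yb'$, multiplied by $Zq_*$ or $(Z+2)\omega_*$. Given the
weight $\sqrt n$ in the norm, its coefficient is at most $Cn^{-1/2}$.
\item The term $\frac1nv_*QYf$. As $\jb x|v_*|\le C$, its coefficient is at most $C/n$.
\item The term $Q\d_s(\omega_*\omega')$. As $Z\d_s=\d_sZ$, $Y\d_s=\d_s(Y-2)$ and
$|Q\omega'|\le n^{-1/2}\w^{1/2}|f|_x$, its coefficient is at most $Cn^{-1/2}$.
\end{itemize}
The other linear terms are bounded by $C_n\|f\|_{\sigma,\theta}$.

In the quadratic terms, and in the products of $\psi_\eps$ with $f$, at most one factor
loses a derivative. When it is $QYf$ or $QZf$, the weight $\jb x$ coming from
\eqref{eq:cauchy} is absorbed by the decay of $v'$ or $b'$. So these terms have Lipschitz
constant at most $C_n(r_n+r_n^c)/(\theta-\theta')$, and \eqref{eq:F1} follows for small $r_n$.

Every term of $\cM f$ contains a factor from the profile, so \eqref{eq:star} gives
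\eqref{eq:F3}. For \eqref{eq:F2}, it only remains to consider the products of the profile
with derivatives of $(\cB_\eps-\cB_0)q'$. In the norm $|\cdot|_x$ they are $O(\jb x^{-c})$ for the
same reason, and $O(\eps^c\jb x^2)$ by \eqref{eq:conv}. Hence they are bounded by a positive
power of $\eps$.

Finally, each term contains a factor that tends to $0$ at infinity relative to its weight,
uniformly in $\sigma$. So all terms belong to the required spaces. After conjugation by
$\varphi_\sigma$ they depend continuously on $\sigma$, since they do so locally uniformly.
\end{proof}

\subsection{The evolution over a time $L$}\label{ss:map}
Composing \eqref{eq:pert} with $\varphi_\sigma$ removes the transport term. By \eqref{eq:F1},
the equation for $f\circ\varphi_\sigma$ falls under Lemma \ref{l:CK} with $a=Cn^{-1/2}$. \emph{We
now fix any $n$ so large that $2aL<c_0\theta_0/8$.} This determines $N_0$, and from here on
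all constants may depend on $n$.

Each use of Lemma \ref{l:CK} costs $\theta_0/8$ in the radius. For small $T$ and small
$f(0)\in X$, we get a solution on $[0,L]$ with
$$\|f(\sigma)\|_{\sigma,7\theta_0/8}\le C\bigl(\|f(0)\|+\eps(0)^c\bigr).$$
The difference of two solutions solves a linear equation that also satisfies
\eqref{eq:F1}, so the solution is Lipschitz in its datum at radius $3\theta_0/4$. By
\eqref{eq:contract}, $f(L)$ belongs to $X_{2\theta_0}$.

The same applies on each interval $[kL,(k+1)L]$. This defines continuous maps
$\cF_k:f(kL)\mapsto f((k+1)L)$ on a fixed ball of $X$. Likewise, replacing $F_\eps$ by $\cM$ in
\eqref{eq:pert} defines a bounded linear map $\cL:X\to X_{2\theta_0}$. By \eqref{eq:F2} and
Lemma \ref{l:CK},
\begin{equation}\label{eq:Fk}
\|\cF_k(f)-\cL f\|\le C\bigl(\|f\|^2+T^ce^{-ck}\bigr).
\end{equation}

\begin{lem}\label{l:spec}
There is $\delta_0<1$ such that the spectrum of $\cL:X\to X$ outside the disc of radius
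$\delta_0$ consists of isolated eigenvalues of finite multiplicity.
\end{lem}
\begin{proof}
By Duhamel's formula and \eqref{eq:F3}, $\cL f$ is the sum of
$$\bigl(e^{-(1+\alpha)L}q',\ e^{-(\alpha-\ell/2)L}\omega'\bigr)\circ\varphi_{-L}$$
and of a term whose norm $|\cdot|_x$ is $O(\jb x^{-c}\|f\|)$. As $|x|\to\infty$, the functions
$h$, $Yh$ and $Zh$ tend to $0$, and
$\w(\varphi_{-L}x)\le(1+o(1))e^{(3+\nu)\alpha L/2}\w(x)$. By \eqref{eq:expo}, there are therefore
$\delta_0<1$ and $x_1$ such that $|\cL f|_x\le\delta_0\|f\|$ for $|x|\ge x_1$. On the part of
$\Omega_{\theta_0}$ where $|x|\le x_1$, the operator $\cL$ is compact by Montel's theorem, since it
takes values in $X_{2\theta_0}$. So $\cL$ multiplies the Kuratowski measure of noncompactness
by at most $\delta_0$. These estimates also hold for complex-valued $f$. The lemma follows
from R.~Nussbaum's theorem \cite{Nu}, by which this factor bounds the essential spectral radius.
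\end{proof}

\subsection{Stability in finite codimension}
Choose $\delta<1$, larger than $\delta_0$ and than the number $e^{-c}$ in \eqref{eq:Fk}, such
that $\cL$ has no spectrum of modulus $\delta$. Let $X=X^u\oplus X^s$ be the associated
spectral splitting, with projectors $\pi_u$ and $\pi_s$. The space $X^u=\cL X^u$ is
finite-dimensional and contained in $X_{2\theta_0}$. For some $\delta_-<\delta<\delta_+$ and all
$k\ge0$,
$$\|\cL^k\pi_s\|\le C\delta_-^k,\qquad\|\cL^{-k}\pi_u\|\le C\delta_+^{-k}.$$

\begin{prop}\label{p:shoot}
There exist $\eta_0,r,T_0>0$ with the following property. Let $T\le T_0$, let $B$ be the
closed ball of radius $r$ in $X^u$, and let $\Gamma:B\to X$ be continuous with
$\|\Gamma(g)-g\|\le\eta_0r$. Then, for some $g\in B$, the solution of \eqref{eq:pert} with
datum $\Gamma(g)$ exists for all $\sigma\ge0$ and satisfies $\|f(kL)\|\le r\delta^k$ for all $k$.
\end{prop}
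\begin{proof}
Let $\cN_k$ be the map $\cF_k-\cL$ composed with the radial retraction of $X$ onto the ball of
radius $r\delta^k$. Given $\eta_0$, \eqref{eq:Fk} ensures that $\|\cN_k\|\le\eta_0r\delta^k$ on $X$
if $r$, and then $T_0$, are small. For $g\in B$, set $f_0=\Gamma(g)$ and
$f_{k+1}=\cL f_k+\cN_k(f_k)$. The map
$$g\longmapsto\pi_uf_0+\sum_{j\ge0}\cL^{-j-1}\pi_u\cN_j(f_j)$$
is continuous from $B$ to $X^u$ and differs from the identity by at most $C\eta_0r$. For
small $\eta_0$, it has a zero by Brouwer's theorem. At this zero,
$$f_k=\cL^k\pi_sf_0+\sum_{j<k}\cL^{k-j-1}\pi_s\cN_j(f_j)-\sum_{j\ge k}\cL^{k-j-1}\pi_u\cN_j(f_j).$$
Hence $\|f_k\|\le C\eta_0r\delta^k\le r\delta^k$. The retractions are thus inactive, and
$f_{k+1}=\cF_k(f_k)$.
\end{proof}

\subsection{The choice of the datum}
Fix $T\le T_0$, and let $\eps_0=T^{(\alpha-\mu)/2}$ and $\mathsf g=\exp(-T^\alpha R-T^\mu s)$. In
the physical variables at time $0$, the function $\mathsf g$ is $e^{-|x|^2}$. Let $\mathcal A$ be
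the space of pairs $\bigl(\frac14(\Delta_z+\eps_0^2\Delta_y)\psi,\omega\bigr)$ in which $\psi$ and
$\omega$ are polynomials in $(R,s)$ times $\mathsf g$. By \eqref{eq:ansatz} and \eqref{eq:vb}, each
element of $\mathcal A$ corresponds to a divergence-free datum $P(x)e^{-|x|^2}$.

\begin{lem}\label{l:dense}
The closure of $\mathcal A$ in $X$ contains $X_{2\theta_0}$.
\end{lem}
\begin{proof}
Let $f=(q,\omega)\in X_{2\theta_0}$. Since $|f|_x$ vanishes at infinity, $e^{-\eta(R+s)}f$ tends
to $f$ in $X$ as $\eta\to0$. So we may assume that $f$ has Gaussian decay. Then
$\psi=\cB_{\eps_0}q$ is a Newtonian potential in $\R^{n+6}$, and is $O(\jb x^{-n-4})$ on
$\Omega_{2\theta_0}$. By Cauchy's inequality, it suffices to approximate $\psi$ and $\omega$ for
the norm $\sup_{\Omega_{3\theta_0/2}}\jb x^5|\cdot|$. We may again assume that $\psi$ has Gaussian decay.

The Fourier transforms of $\psi$ and $\omega$, and their derivatives, are then
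$O(e^{-\theta(|\xi_z|+|\xi_y|)})$ for all $\theta<2\theta_0$. So we may cut them off. A function
whose Fourier transform is in $\cC_c^\infty$ is the convolution of $\mathsf g$ with a Schwartz
function, hence a limit of combinations of translates of $\mathsf g$. Each translate is
$\mathsf g$ times the exponential of an affine function, whose Taylor series converges for our
norm. Averaging over $O(4)\times O(n+2)$ finally gives polynomials in $(R,s)$.
\end{proof}

Apply the lemma to $f_*$ and to a basis of $X^u$. We get an affine map $\Gamma$ that satisfies
the hypothesis of Proposition \ref{p:shoot} and is such that $f_*+\Gamma(g)\in\mathcal A$ for all
$g$. Hence \eqref{eq:S} has a global solution $f_*+f$ with datum in $\mathcal A$, and
\begin{equation}\label{eq:final}
|f(\sigma)|_x+\jb x\bigl(|v'|+|b'|\bigr)\le Ce^{-c\sigma}
\end{equation}
on a fixed tube, for all $\sigma\ge0$.

\subsection{Final checking}
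Return to the physical variables. On compact subintervals of $[0,T)$, the functions $v$, $b$
and the field $(-bz,vy/n)$ are bounded and holomorphic on a tube. So all their spatial
derivatives are bounded. The linear transport equations \eqref{eq:reduced} then show that
$\omega$, and next $q$, remain in the Schwartz class, together with their time derivatives.
Therefore the derivatives of order $k$ of $\psi$ and $\d_t\psi$ are $O(\jb x^{-n-4-k})$. The field
$u$ defined by \eqref{eq:ansatz} is thus in $\cC^1([0,T);W^{k,p}(\R^N))$ for all $k$ and $p$. By
Section \ref{s:tools}, it solves \eqref{eq:euler}. It is the only solution in this class, by the
usual energy estimate (see for instance \cite{Da}).

Theorem \ref{th:profile} is a restatement of \eqref{eq:final}. In terms of the rescaled
functions and variables,
$$u=\Bigl(-\tau^{\frac\alpha2-1}\,bz+\tau^{\frac\mu2-1}\,\frac{\omega z^\perp}{\sqrt n},\
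\tau^{\frac\mu2-1}\,\frac{vy}n\Bigr).$$
By \eqref{eq:star} and \eqref{eq:final}, the quantities $bz$, $\omega z$ and $vy$ are bounded.
This gives the upper bound in Theorem \ref{th:main}, with $\gamma=\mu/2<\gamma_0$. At
$(R,s)=(1,0)$, the function $\omega$ tends to $\omega_*(1,0)>0$. This gives the lower bound at the
points $x_t=(\tau^{\alpha/2},0,\dots,0)$. Both theorems are proved.\qed

\appendix
\section{The equation of the core}

We prove Proposition \ref{p:core}. Let a dot stand for $\mu s\d_s$, and set $\xi=\dot\Phi$ and
$p=e^\Phi/(\mu s)$. Equation \eqref{eq:core} becomes
\begin{equation}\label{eq:plane}
\dot\xi=(p-1)\xi-\beta,\qquad\dot p=(\xi-\mu)p,\qquad\beta=2-\mu .
\end{equation}
For $\mu>0$, this system has a saddle at $(\mu,2/\mu)$, and a sink at $(-\beta,0)$ with
eigenvalues $-1$ and $-2$. We look for an invariant curve on which $\dot\xi=\xi(\mu-\xi)G(\xi)$,
that is,
\begin{equation}\label{eq:curve}
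p\,\xi=\beta+\xi+\xi(\mu-\xi)G(\xi).
\end{equation}
Substituting in the equation for $p$, we find that the curve is invariant if
\begin{equation}\label{eq:G}
\xi^2(\mu-\xi)G'=\cH(\xi,G,\mu):=\beta-\frac{\beta+\xi}G+\xi^2G-\xi(\mu-\xi).
\end{equation}
We need a solution that is holomorphic at $\xi=0$, where necessarily $G=1$.

\subsubsection*{Step 1. There is no such solution for $\mu=0$}
Suppose there is one. On the curve \eqref{eq:curve} we have $\zeta:=p-\xi-1=2/\xi+O(\xi)$. So
$\xi$ is a holomorphic function of $\zeta$ near infinity, where it vanishes, and
\eqref{eq:plane} gives
\begin{equation}\label{eq:liou}
(2+\xi)\frac{d\xi}{d\zeta}=\xi^2+\zeta\xi-2 .
\end{equation}
Let $a\ge0$ be the least number such that $\xi$ extends to $\Re\zeta>a$ with $|\xi|<\sqrt2$. As
\eqref{eq:liou} is regular for $|\xi|\le\sqrt2$, the function $\xi$ extends beyond the line
$\Re\zeta=a$. If $a>0$, then $|\xi|=\sqrt2$ at some point of this line. That point is a maximum
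of $|\xi|$ on the closed half-plane, so $\xi'/\xi=-k$ there, with $k\ge0$ real. Dividing
\eqref{eq:liou} by $\xi$ gives
$$-k(2+\xi)=\xi-\bar\xi+\zeta .$$
Taking real parts, we get $a\le0$, a contradiction. Thus $\xi$ extends to $\Re\zeta\ge0$.

In the same way $\xi$ extends to $\Re\zeta\le0$, the sign of $k$ being reversed. The two
extensions agree on the imaginary axis, by uniqueness for \eqref{eq:liou}. So $\xi$ is entire
and vanishes at infinity. Hence $\xi\equiv0$, which does not solve \eqref{eq:liou}.

\subsubsection*{Step 2. Two distinguished solutions}
Introduce the variable
$$t=-\mu^{-2}\bigl(\mu/\xi+\log(1-\mu/\xi)\bigr),\qquad
\frac{dt}{d\xi}=\frac1{\xi^2(\mu-\xi)},$$
so that \eqref{eq:G} reads $dG/dt=\cH$. This Schwarz--Christoffel map sends the upper
half-plane onto $\{\Im t>-\pi/\mu^2\}\setminus\R^+$. The intervals $(-\infty,0)$, $(0,\mu)$ and
$(\mu,\infty)$ go respectively to the upper side of the slit, to the line $\Im t=-\pi/\mu^2$
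(from left to right), and to the lower side of the slit. For $\mu=0$ the map is
$t=1/(2\xi^2)$. The inverse map $\xi_\mu(t)$ satisfies
$$|\xi_\mu(t)|\le C(\mu+|t|^{-1/2}),\qquad|\d_\mu\xi_\mu(t)|\le C .$$
For the second bound, note that with $w=\mu/\xi$ we have
$\d_\mu\xi_\mu=w^{-1}+2w^{-3}(1-w)(w+\log(1-w))$, which is bounded in the lower half-plane.

For a large fixed $t_0$ and small $\mu\ge0$, consider the subsets of the closed slit domain
\begin{align*}
U_0&=\{\Im t-\Re t\ge t_0\}\cup\{\Im t\ge0,\ \Im t+\Re t\ge t_0\},\\
U_1&=\{\Im t\le-t_0\}\cup\{\Im t\le0,\ \Re t\ge t_0\}.
\end{align*}
Here $U_0$ meets the upper side of the slit and $U_1$ meets its lower side. They are invariant
under translation by $e^{i\pi/4}\R^+$ and by $\R^+$ respectively, and $\xi_\mu$ is small on both.
We have $\cH(\xi,1,\mu)=O(|\xi|)$ and $\d_G\cH=2+O(|\xi|+\mu+|G-1|)$. So the equation
$$G(t)=1-\int e^{-2t'}\bigl(\cH-2(G-1)\bigr)(t+t')\,dt',$$
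with integration over the corresponding ray, is a contraction near $G=1$. It gives solutions
$G_j$ of \eqref{eq:G} on $U_j$, uniformly close to $1$, with $|\d_\mu G_j|\le C$ at fixed $t$.

On a horizontal ray going to the right, the solution close to $1$ is unique. Hence $G_0$ is
real on the upper side of the slit, and $G_1$ is real on its lower side and on the line
$\Im t=-\pi/\mu^2$. For $0<\xi<\mu$, the curve \eqref{eq:curve} defined by $G_1$ is a trajectory
tending to the saddle. It is the branch of the stable manifold that lies in $\xi<\mu$.

\subsubsection*{Step 3. The choice of $\mu_0$}
The difference $\Theta=G_0-G_1$ solves a linear equation $d\Theta/dt=a(t,\mu)\Theta$ on the connected
set $U_0\cap U_1$, with $|a-2|\le1/4$ and $|\d_\mu a|\le C$. This set contains the segment
joining
$$t_1=-t_0(2+i)\qquad\text{and}\qquad t_2=-\pi\mu^{-2}(2+i).$$
For $\mu=0$ we have $\Theta(t_1)\ne0$. Otherwise $G_0$ and $G_1$ would glue into a bounded solution
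on an upper half-disc around $\xi=0$, real on the diameter. By reflection it would be
holomorphic at $0$, contrary to Step 1.

So for small $\mu>0$ we may write $\log\Theta(t_2)=\log\Theta(t_1)+\int_{t_1}^{t_2}a\,dt$, and
\begin{equation}\label{eq:wind}
\frac d{d\mu}\arg\Theta(t_2)=\frac{2\pi}{\mu^3}\Im\bigl((2+i)a(t_2,\mu)\bigr)+O(\mu^{-2})
\ge\frac{2\pi}{\mu^3}.
\end{equation}
Therefore there are arbitrarily small $\mu_0>0$ for which $\Theta(t_2)$ is real and
\emph{negative}.

For such a $\mu_0$, the function $G_0$ is real at the point $\xi_2\in(0,\mu_0)$ corresponding
to $t_2$, hence on $(0,\xi_2]$. As $U_0$ contains the image of an upper half-disc around $0$,
reflection shows that $G_0$ is holomorphic at $\xi=0$. The equation
$\mu_0s\xi'=\xi(\mu_0-\xi)G_0(\xi)$ then has a holomorphic solution $\xi=\mu_0\beta_0s+O(s^2)$. With
$p$ given by \eqref{eq:curve}, the function $\Phi_0=\log(\mu_0sp)$ is a holomorphic solution of
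\eqref{eq:core} near $s=0$.

\subsubsection*{Step 4. Proof of (i)}
As $s$ increases, the trajectory reaches $\xi=\xi_2$. Since $\Theta(t_2)<0$, it lies there strictly
below the stable manifold. It cannot reach the line $\xi=\mu_0$, because $\dot\xi=\mu_0p-2<0$ on
the part of that line below the saddle. Also $\dot\xi<0$ on $\xi=0$. So $\xi<\mu_0$ at all times,
$p$ decreases, and the solution is global.

If $\xi$ stayed positive, the trajectory would be bounded and $p$ would be constant on its
limit set. That set would then be the saddle, which is excluded. So $\xi$ is eventually
negative, $p$ tends to $0$ exponentially, and the trajectory tends to the sink. Hence
$v_0=\xi+\beta_0=O(s^{-1/\mu_0})$ and $p=O(s^{-2/\mu_0})$. The orbit is bounded for $s\ge c$, so
the flow of \eqref{eq:plane} along it is defined for small complex times. This extends the
solution and its bounds to a sector, and proves (i).

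\subsubsection*{Step 5. Proof of (ii)}
Let $(\Psi,\mu')$ be a real solution of the linearized problem, holomorphic near $0$, with
$\Psi(0)=0$. If $\mu'=0$, then $\mu_0s\d_s(\mu_0s\d_s+1)\Psi=\d_s(E_0\Psi)$. Comparing the orders of
vanishing of the two sides gives $\Psi=0$.

Otherwise, we may assume that $\mu'=1$. For the family $(\Phi_0+h\Psi,\mu_0+h)$, the function
$\xi=\dot\Phi$ is a local coordinate at $s=0$, and $G=\dot\xi/(\xi(\mu-\xi))$ is holomorphic in
$(\xi,h)$. So $\d_hG|_{h=0}$ is a real solution, holomorphic at $\xi=0$, of the equation obtained
by differentiating \eqref{eq:G} in $\mu$. The function $\d_\mu G_0$, taken at fixed $\xi$, solves
the same equation and is bounded as $\xi\to0^-$. Nonzero solutions of the homogeneous
equation are unbounded as $t\to+\infty$, so the two functions coincide.

It follows that $\d_\mu G_0$ is real on $(0,\xi_2]$. As $\xi_\mu(t_2)$ and $G_1(t_2)$ are real for
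all $\mu$, the derivative $\frac d{d\mu}\Theta(t_2)$ is real at $\mu_0$. This contradicts
\eqref{eq:wind}, and Proposition \ref{p:core} is proved.\qed

\end{document}
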